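\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs,cite}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{alg}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bLa}{\bm{\Lambda}}
\newcommand{\vd}{\mathbf{d}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\vp}{\mathbf{p}}
\newcommand{\vq}{\mathbf{q}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\vw}{\mathbf{w}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vy}{\mathbf{y}}
\newcommand{\vz}{\mathbf{z}}
\newcommand{\vxi}{\bm{\xi}}
\newcommand{\vze}{\bm{\zeta}}
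\newcommand{\vde}{\bm{\delta}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\T}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Equilibrium Threshold of Large Lotka--Volterra Systems via Approximate Message Passing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lotka--Volterra equations with random interactions are a standard model of ecosystems with many species. Statistical physics predicts a single stable equilibrium for interaction strengths below $\sqrt2/(1+\gamma)$, where $\gamma$ is the correlation between reciprocal interactions. The proofs known to us stop at $1/\sqrt{2(1+\gamma)}$. Using the decoupling property of approximate message passing (AMP), we prove existence, uniqueness, local stability, and the predicted abundance distribution up to the conjectured threshold for every $\gamma\in(-1,1]$. For independent, negatively correlated, and symmetric interactions, we also prove convergence of the dynamics from distant initial states throughout this range. The threshold is sharp when the mean interaction vanishes or $\gamma\le0$.
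\end{abstract}

\section{Introduction}

We study the long-time behavior of $n$ species whose abundances $\vx(t)\in(0,\infty)^n$ obey the Lotka--Volterra (LV) equations
\begin{align*}
(\mathrm{LV})\quad \dot x_i=x_i\,g_i(\vx),\qquad \vg(\vx)=\mathbf 1-\vx+\bA\vx .
\end{align*}
The interaction matrix is $\bA=\sigma\bW-\frac{\mu}{n}\mathbf 1\mathbf 1^\T$, with interaction strength $\sigma>0$ and mean competition $\mu\ge0$. The matrix $\bW$ is centered Gaussian with
\[
\E[W_{ij}W_{kl}]=(\delta_{ik}\delta_{jl}+\gamma\,\delta_{il}\delta_{jk})/n,\qquad\gamma\in(-1,1].
\]
Thus $\gamma=0$ gives independent interactions, $\gamma=1$ symmetric ones, and $\gamma<0$ favors predator--prey pairs. We call $\vx\ge0$ an \emph{equilibrium} if $\vg(\vx)\le0$ and $x_ig_i(\vx)=0$ for all $i$. The inequality says that no absent species can invade. The limit of any convergent positive solution of (LV) is an equilibrium.

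May \cite{May} asked how strong random interactions can be before a large system loses stability. For (LV), non-rigorous cavity and mean-field calculations \cite{OD,Bunin,Galla} give the answer
\begin{align}\label{eq:sc}
\sigma_c=\frac{\sqrt2}{1+\gamma}.
\end{align}
Below $\sigma_c$, they predict a unique stable equilibrium whose abundances follow a truncated Gaussian law. Proving this prediction has been an open problem; see \cite{survey,AHMN,GHN}.

\subsection{Contributions}

Jeon, Ghods, Maleki, and Studer \cite{JGMS} use AMP to decouple a large MIMO system into scalar Gaussian channels, and read off exact thresholds from the fixed points of the scalar state evolution (SE). We carry this idea over to (LV). The decoupling holds simultaneously for all vectors in the span of linearly many adaptive matrix--vector queries. It therefore applies to AMP and to the trajectory together, and the slope of the SE map yields a Lyapunov inequality along the trajectory.

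For every $\gamma$ and every $\sigma<\sigma_c$, we show that there is exactly one equilibrium, that it has the predicted law, and that it attracts a neighborhood whose size does not shrink with $n$ (Theorem~\ref{thm:eq}). For $\gamma\le0$ and $\gamma=1$, we show that solutions started far away converge to it (Theorem~\ref{thm:dyn}). This holds at finite $n$ as $t\to\infty$. Theorem~\ref{thm:conv} gives the converse. One gap remains below the threshold: for $0<\gamma<1$, we prove attraction from distant states in only part of the range $\sigma<\sigma_c$.

\subsection{Relevant Prior Art}

If $\bA+\bA^\T\prec2\bI$, then (LV) has a globally stable equilibrium \cite{TA}. Clenet, El Ferchichi, and Najim \cite{CEN} showed that this criterion holds for $\sigma<1/\sqrt{2(1+\gamma)}$. In that range, Akjouj \emph{et al.}~\cite{AHMN} (for $\gamma=1$) and Gueddari, Hachem, and Najim \cite{GHN} (for general $\gamma$) obtained the abundance law by AMP. These two papers are the closest to ours, and Algorithm~\ref{alg} is a stationary form of their iteration. For larger $\sigma$ the criterion fails; at $\gamma=0$ it covers half of the predicted range. Counting equilibria by the Kac--Rice formula was proposed for nonlinear May models in \cite{FK}, and carried out for (LV) with methods of statistical physics in~\cite{Ros}.

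Several of our tools have precedents. Gaussian conditioning is due to \cite{Bolt,BM}, with a non-asymptotic version in \cite{LW}. Continuous dynamics were approximated by AMP in \cite{CCM}. AMP, Kac--Rice bounds, and local convexity were combined in \cite{CFM}. Our local stability argument follows the method of integral quadratic constraints \cite{MR}.

\subsection{Notation}

We write $\ip{\vu}=\frac1n\sum_iu_i$, $\ip{\vu,\vv}=\frac1n\sum_i\bar u_iv_i$, and $\|\vu\|^2=\ip{\vu,\vu}$. Matrix norms are operator norms. Scalar functions act entrywise, and $u_\pm=\max(\pm u,0)$. The vector $\vv_B$ equals $\vv$ on the index set $B$ and zero elsewhere. Distances between laws are Wasserstein-2 distances, $Z\sim\mathcal N(0,1)$, and $s=\sigma(1+\gamma)$. Constants $c,C>0$ do not depend on $n$. An event holds \emph{w.e.p.}\ (with exponentially high probability) if it fails with probability at most $e^{-cn}$ for all large $n$. We always work on the event $\|\bW\|\le3$, which holds w.e.p.

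\section{LV-AMP: Computing Equilibria using AMP}

This section gives the algorithm and the decoupling property on which Section~\ref{sec:main} rests. All proofs are in the appendices.

\subsection{The LV-AMP Algorithm}

Let $w_k(\Delta)=\E[(\Delta+Z)^k1\{\Delta+Z>0\}]$. The fixed-point equation of the SE reduces to
\begin{align}\label{eq:fp}
\frac1\sigma=\sqrt{w_2(\Delta)}+\gamma\frac{w_0(\Delta)}{\sqrt{w_2(\Delta)}}.
\end{align}
Given a solution $\Delta>0$, define
\begin{gather*}
\phi=w_0,\qquad\theta=w_0/w_2,\qquad\kappa=1+\gamma\theta,\\
b=(\Delta+\mu\kappa w_1)^{-1},\quad a=b\Delta,\quad X^\star=\kappa(a+bZ)_+ .
\end{gather*}
Since $\sigma\kappa\sqrt{w_2}=1$, these quantities satisfy
\begin{align}\label{eq:id}
\sigma^2\E[X^{\star2}]=b^2,\quad a=1-\mu\E X^\star,\quad\theta=\sigma^2\kappa^2\phi .
\end{align}

\begin{lem}\label{lem:fp}
The right side of \eqref{eq:fp} increases strictly from $1/\sigma_c$ to $\infty$ on $\Delta\ge0$. For $\sigma<\sigma_c$, the unique positive solution satisfies $\theta<1$ and $s^2\phi<1$.
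\end{lem}

\begin{alg}\label{alg}
Set $\vx^{-1}=\mathbf 0$ and $\vx^0=(b/\sigma)\mathbf 1$. For $t\ge0$, compute
\begin{align*}
\vxi^t&=a+\sigma\bW\vx^t-(1-1/\kappa)\,\vx^{t-1},&\vx^{t+1}&=\kappa\,\vxi^t_+ .
\end{align*}
\end{alg}

\subsection{Adaptive Queries Decouple Large LV Systems}

A \emph{query algorithm} learns about $\bW$ only through products $\bW\vv$. Each query $\vv$ may depend on earlier answers and on independent randomness.

\begin{lem}\label{lem:dec}
For all $\eps,K>0$ and $d\in\mathbb N$, there is $c>0$ with the following property for large $n$. Fix $\vu\in[-K,K]^n$ and an algorithm with at most $cn$ queries. There are a subspace $\cQ$ containing the queries and a linear map $\eta:\cQ\to\mathbb R^n$, with adjoint $\eta^*$, such that with probability at least $1-e^{-cn}$:
\begin{itemize}
\item[(a)] $\|\bW\vv-\eta\vv-\gamma\eta^*\vv\|\le\eps\|\vv\|$ for all $\vv\in\cQ$;
\item[(b)] for all $\vv_1,\dots,\vv_d\in\cQ$ of norm at most one, the empirical law of $(\vu,\eta\vv_1,\dots,\eta\vv_d)$ is within $\eps$ of the product of the empirical law of $\vu$ and $\mathcal N(0,(\ip{\vv_i,\vv_j})_{ij})$.
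\end{itemize}
Algorithms that share their first queries can be given the same $\eta$ on the span of those queries.
\end{lem}

Here $\eta\vv$ is the Gaussian noise of the decoupled channel, and $\gamma\eta^*\vv$ is the Onsager term. Since $\mu\ge0$, part (a) implies
\begin{align}\label{eq:quad}
\ip{\vv,\bA\vv}\le s\ip{\vv,\eta\vv}+\sigma\eps\|\vv\|^2,\qquad\vv\in\cQ .
\end{align}

\begin{lem}\label{lem:se}
Let $\sigma<\sigma_c$ and $\eps>0$, and fix $t$ large enough. Query $\vx^0,\dots,\vx^{t+1}$, and put $\hat\vxi=\vxi^t$ and $\hat\vx=\vx^{t+1}$. Then w.e.p.\ the empirical law of $\hat\vxi$ is within $\eps$ of $\mathcal N(a,b^2)$, and
\[
\|\hat\vxi-a-\sigma\eta\hat\vx\|+\big|\sigma\|\hat\vx\|-b\big|+\|\vg(\hat\vx)+\hat\vxi_-\|\le\eps .
\]
\end{lem}

We call $\eps$ the \emph{accuracy} of LV-AMP.

\section{Uniqueness and Stability of the Equilibrium}\label{sec:main}

We now pass from the approximate equilibrium $\hat\vx$ to exact statements about (LV).

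\subsection{From the SE Fixed Point to the Equilibrium}

For $\re z\ge0$, let $\bD_z$ be diagonal with entries $\hat x_i/(z+\hat x_i)$, taken to be zero if $\hat x_i=0$. These are the transfer functions of the linearized species. The next lemma shows that the linearization is stable, with room for a small set $B$ of species on which it is not accurate.

\begin{lem}\label{lem:rob}
Let $\sigma<\sigma_c$. There are $\beta,C_1,C_2>0$ such that, for every sufficiently small accuracy, the following holds w.e.p. For all $\re z\ge0$, all $\vv\in\mathbb C^n$, and all $B\supseteq\{i:0<\hat x_i<1/n\}$ with $|B|\le\beta n$,
\begin{align}\label{eq:rob}
\|\vv\|^2\le C_1\|(\vv-\bD_z\bA\vv)_{B^c}\|^2+C_2\re\ip{\vv_B,\vv-\bA\vv}.
\end{align}
\end{lem}

For an equilibrium $\vx^\star$, we use Volterra's function
\[
V(\vx)=\ip{\vx-\vx^\star-\vx^\star\log(\vx/\vx^\star)}\ge0,
\]
where the logarithmic term is dropped if $x_i^\star=0$.

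\begin{thm}\label{thm:eq}
Let $\gamma\in(-1,1]$, $\mu\ge0$, and $\sigma<\sigma_c$. There are $c,C>0$ such that, for every $\eps>0$, w.e.p.:
\begin{itemize}
\item[(a)] \textup{(LV)} has exactly one equilibrium $\vx^\star$.
\item[(b)] Its empirical law is within $\eps$ of the law of $X^\star$. Its support $S$ satisfies $\big||S|/n-\phi\big|\le\eps$ and $\|(\bI-\bA_{SS})^{-1}\|\le C$.
\item[(c)] Every positive solution with $V(\vx(0))\le c$ is global, converges to $\vx^\star$, and has $\int_0^\infty\|\vx-\vx^\star\|^2dt\le CV(\vx(0))$.
\end{itemize}
\end{thm}

\subsection{Convergence Conditions for the Dynamics}

Along solutions, $\dot V=\ip{\vx-\vx^\star,\vg(\vx)}$. The classical criterion makes this negative for all $\vx\ne\vx^\star$. We need it only on the query space. Define
\[
c_0=\begin{cases}(1-s^2\phi)/2,&\gamma\le0,\\(1-(1+\gamma^2)\theta)/(2\kappa),&\gamma>0.\end{cases}
\]

\begin{lem}\label{lem:diss}
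Let $\sigma<\sigma_c$ and $R,\eps>0$. Run LV-AMP to sufficiently small accuracy, followed by a bounded number of further queries. Then w.e.p.\ every $\vx\in\cQ$ with $\vx\ge0$ and $\|\vx\|\le R$ satisfies $\ip{\vx-\hat\vx,\vg(\vx)}\le-c_0\|\vx-\hat\vx\|^2+\eps$.
\end{lem}

The trajectory stays close to such a query space, although the vector field of (LV) is not globally Lipschitz.

\begin{lem}\label{lem:traj}
Let $\sigma<\sigma_c$ and $K,T\ge1$. There is $R$ such that the following holds for every $\eps>0$ and deterministic $\vx(0)\in[1/K,K]^n$. An algorithm with a bounded number of queries produces a piecewise constant path $\bar\vx(t)\ge0$ whose values are queries. W.e.p., the solution of \textup{(LV)} exists on $[0,T]$, $\sup_t\|\bar\vx(t)\|\le R$, and $\int_0^T\|\vx-\bar\vx\|^2dt\le\eps$.
\end{lem}

\begin{thm}\label{thm:dyn}
Let $\mu\ge0$ and $\sigma<\sigma_c$.
\begin{itemize}
\item[(a)] Suppose that $\gamma\le0$ or $(1+\gamma^2)\theta<1$. Fix $K\ge1$, and let $\vx(0)\in[1/K,K]^n$ be independent of $\bW$. Then w.e.p.\ the solution is global, $\vx(t)\to\vx^\star$ as $t\to\infty$, and $\int_0^\infty\|\vx-\vx^\star\|^2dt\le C$.
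\item[(b)] If $\gamma=1$, then w.e.p.\ every positive solution converges to $\vx^\star$.
\end{itemize}
\end{thm}

\subsection{Sharpness and Operating Regimes}

The matrix $(\bI-\bA_{SS})^{-1}$ is the response of the surviving species to a change in their growth rates. The divergence of this response is the criterion by which \eqref{eq:sc} was predicted in \cite{Bunin}.

\begin{thm}\label{thm:conv}
Let $\sigma>\sigma_c$ and $K>0$. Then w.e.p.:
\begin{itemize}
\item[(a)] If $\mu=0$, every equilibrium has $\|\vx\|>K$.
\item[(b)] If $\gamma\le0$ and $\mu\ge0$, the support $S$ of every equilibrium satisfies $s^2|S|/n>1$ and $\|(\bI-\bA_{SS})^{-1}\|>K$.
\end{itemize}
\end{thm}

There are thus three regimes; see Table~\ref{tbl}.

\subsubsection*{(i) $\sigma<1/\sqrt{2(1+\gamma)}$} The classical criterion holds, and all positive solutions converge \cite{TA,CEN}.

\subsubsection*{(ii) $1/\sqrt{2(1+\gamma)}\le\sigma<\sigma_c$} The equilibrium remains unique and stable, and its survivors obey May's bound $s^2|S|/n<1$.

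\subsubsection*{(iii) $\sigma>\sigma_c$} For $\mu=0$, no equilibrium of bounded norm is left. For $\gamma\le0$, every equilibrium violates May's bound.

\begin{table}[t]
\centering
\caption{Thresholds for common interaction ensembles}\label{tbl}
\begin{tabular}{lccc}
\toprule
$\gamma$&Earlier proofs&$\sigma_c$&Attraction from distant states\\
\midrule
$-1/2$&1.000&2.828&all $\sigma<\sigma_c$\\
$0$&0.707&1.414&all $\sigma<\sigma_c$\\
$1/2$&0.577&0.943&$\theta<4/5$\\
$1$&0.500&0.707&all $\sigma<\sigma_c$\\
\bottomrule
\end{tabular}
\end{table}

\section{Conclusions}

Decoupling and a scalar fixed-point analysis establish the predicted single-equilibrium phase of Gaussian LV systems with $\mu\ge0$. For $\gamma\le0$ and $\gamma=1$, they also give convergence of the dynamics throughout this phase. Attraction from distant states for $0<\gamma<1$ with $(1+\gamma^2)\theta\ge1$ is left open. So are the case $\mu<0$ and the nature of the dynamics above $\sigma_c$.

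\appendices

\section{Proof of Lemma~\ref{lem:fp}}

We have $w_2=w_0+\Delta w_1$, $w_2'=2w_1$, $w_0'=w_1-\Delta w_0>0$, and $w_1^2\le w_0w_2$. For $\Delta\ge0$, the right side of \eqref{eq:fp} has derivative
\[
\frac{w_1w_2-\gamma\Delta(w_0w_2-w_1^2)}{w_2^{3/2}}\ge\frac{w_1-\Delta w_0}{\sqrt{w_2}}>0 .
\]
It equals $1/\sigma_c$ at zero and is unbounded. For $\Delta>0$ we have $w_2>w_0$, so $\theta<1$. Finally, \eqref{eq:id} gives $\kappa^2(1-s^2\phi)=(1-\theta)(1-\gamma^2\theta)>0$.

\section{Proof of Lemma~\ref{lem:dec}}\label{app:dec}

After Gram--Schmidt and padding, the queries are $k=\lfloor cn\rfloor$ vectors $\vq_1,\dots,\vq_k$ that are orthonormal in the Euclidean sense. Let $\cQ$ be their span. The law of $\bW$ is invariant under orthogonal conjugation, and conditioning on earlier answers is linear conditioning. Given these answers, $\bW\vq_j$ therefore has independent Gaussian coordinates in any orthonormal basis extending $\vq_1,\dots,\vq_j$. Along $\vq_i$ with $i<j$, the mean is $\gamma\vq_j^\T\bW\vq_i$ and the variance is $(1-\gamma^2)/n$. The other coordinates are centered, with variance $(1+\gamma)/n$ along $\vq_j$ and $1/n$ elsewhere. Enlarging the probability space if necessary, we can write
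\[
\bW\vq_j=\vz_j+\gamma\sum_{i<j}(\vz_i^\T\vq_j)\vq_i+\sum_{i\le j}c_{ij}T_{ij}\vq_i .
\]
Here $\vz_j\sim\mathcal N(0,\bI/n)$ is independent of the past, $T_{ij}=\vq_i^\T\vz_j$ for $i\le j$, $c_{jj}=\sqrt{1+\gamma}-1$, and $c_{ij}=\sqrt{1-\gamma^2}-1$ for $i<j$. Define $\eta\vq_j=\vz_j$. The construction is sequential, which gives the last claim of the lemma.

On $\cQ$, the map $\bW-\eta-\gamma\eta^*$ has matrix $(c_{ij}T_{ij})-\gamma\bT^\T$, of norm at most $4\|\bT\|$. The upper triangular $k\times k$ matrix $\bT$ has independent $\mathcal N(0,1/n)$ entries. Hence $\E\|\bT\|\le2\sqrt c$, and Gaussian concentration gives (a).

For (b), fix the coefficients of $\vv_1,\dots,\vv_d$ in the basis $(\vq_j)$. The rows of $(\eta\vv_1,\dots,\eta\vv_d)$ are then i.i.d.\ with the stated Gaussian law. The distance in (b) has mean $o(1)$, uniformly, and is $\sqrt d$-Lipschitz in the Frobenius norm of $[\vz_1,\dots,\vz_k]$. It exceeds $\eps/2$ with probability at most $e^{-c'n}$, where $c'$ does not depend on $c$. Since $\|\eta\|\le2$ w.e.p., a union bound over a net of $(C/\eps)^{dk}$ coefficient arrays proves (b) for small $c$.

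\section{Proof of Lemma~\ref{lem:se}}\label{app:se}

Write $\approx$ for errors that vanish, at fixed $t$, with the tolerance in Lemma~\ref{lem:dec}. We show by induction that $\vxi^t\approx a+\sigma\eta\vx^t$ and $\sigma\|\vx^t\|\approx b$. For $t=0$, this follows from $\eta^*\mathbf 1\approx\mathbf 0$. If it holds at $t$, then $\vx^{t+1}\approx\kappa(a+\sigma\eta\vx^t)_+$, which has the right norm by \eqref{eq:id}. For every unit $\vv\in\cQ$, Lemma~\ref{lem:dec}(b) and Stein's identity give $\ip{\eta\vv,\vx^{t+1}}\approx\sigma\kappa\phi\ip{\vv,\vx^t}$. Thus $\eta^*\vx^{t+1}\approx\sigma\kappa\phi\vx^t$. Since $\gamma\sigma^2\kappa\phi=1-1/\kappa$, Lemma~\ref{lem:dec}(a) completes the step.

Let $N,N'$ be centered and jointly Gaussian with variance $b^2$. The derivative of $\E[(a+N)_+(a+N')_+]$ in their covariance is $\Prob(N>-a,N'>-a)\le\phi$. Integrating,
\begin{align}\label{eq:contr}
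\E[((a+N)_+-(a+N')_+)^2]\le\phi\,\E[(N-N')^2].
\end{align}
Hence $\|\vx^{t+1}-\vx^t\|^2\le\theta\|\vx^t-\vx^{t-1}\|^2$ up to vanishing errors, and consecutive iterates are close for large $t$. As $1-\mu\ip{\vx^{t+1}}\approx a$, the vector $\vg(\vx^{t+1})$ is then close to $\vxi^t-\vx^{t+1}/\kappa=-\vxi^t_-$. All claims follow.

\section{Proof of Lemma~\ref{lem:rob}}

Let $\hat S=\{i:\hat\xi_i>0\}$. If $Z'$ is standard Gaussian with correlation $\rho$ with $Z$, then
\[
\E[Z'^21\{Z>-\Delta\}]=\phi-\rho^2\Delta w_0'(\Delta)\le\phi .
\]
Put $c_2=(1-s\sqrt\phi)/3>0$. Fix a small tolerance in Lemma~\ref{lem:dec}, with $d=2$ and rate $c_1$. Let $\mathcal E$ be the event of Lemma~\ref{lem:se} intersected with $\|\bW\|\le3$. Consider any algorithm that starts with LV-AMP and makes at most $c_1n$ queries. On $\mathcal E$, outside an event of probability $e^{-c_1n}$, \eqref{eq:quad} and Cauchy--Schwarz give
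\begin{align}\label{eq:coer}
\re\ip{\vv,\bA\vv}\le(1-2c_2)\|\vv\|^2
\end{align}
for all $\vv\in\cQ+i\cQ$ supported on $\hat S\cup B$. This requires only that the accuracy and $\beta$ are small, because Lemma~\ref{lem:dec}(b) makes $\|(\eta\vv)_B\|/\|\vv\|$ small.

Fix $z$ and $B$, and let $G=\hat S\setminus B$. On $\mathbb C^G$, define
\[
\bLa=\mathrm{diag}(1+z/\hat x_i),\qquad\bM=(\bI+h\bLa)^{-1}(\bI+h\bA_{GG}),
\]
with a constant $h>0$ such that $h\|\bA\|^2\le2c_2$. If $\vv\in\mathbb C^G$ satisfies \eqref{eq:coer}, then $\|\bM\vv\|\le\varrho\|\vv\|$, where $\varrho=1-hc_2/(1+h)<1$.

\emph{From queries to all vectors.} Draw an independent standard complex Gaussian vector $\vp$. Query the real and imaginary parts of $\bM^j\vp_G$ for $j\le k$, with $k$ fixed. On $\mathcal E$, we get $\|\bM^j\vp_G\|\le\varrho^j\|\vp\|$ except with probability $e^{-c_1n}$. Let $\nu^2=1-e^{-c_1/2}$. Given $\bW$, the correlation of $\vp$ with a top right singular vector of $\bM^j$ has modulus at least $\nu$ with probability $(1-\nu^2)^{n-1}\ge e^{-c_1n/2}$. Therefore
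\[
\Prob\big(\mathcal E,\ \|\bM^j\|>\varrho^j/\nu\text{ for some }j\le k\big)\le ke^{-c_1n/2}.
\]
Take $\varrho^k\le\nu/2$. Outside this event, the series
\[
(\bLa-\bA_{GG})^{-1}=h\textstyle\sum_{j\ge0}\bM^j(\bI+h\bLa)^{-1}
\]
has norm at most $C$, and its tail from $j=k$ has norm at most $C\varrho^k$. The constant does not depend on $k$.

\emph{The exceptional species.} For $\vf\in\mathbb C^B$, set $\vv'=\vf+(\bLa-\bA_{GG})^{-1}(\bA\vf)_G$. Query the coordinate vectors of $B$ and, for each of them, the first $k$ terms of the series. This takes $O(k\beta n)$ queries. Every $\vv'$ is then within $C\varrho^k\|\vf\|$ of a vector that equals $\vf$ on $B$ and satisfies \eqref{eq:coer}. For large $k$, it follows that $\re\ip{\vv',\vv'-\bA\vv'}\ge c_2\|\vf\|^2$. On $G$ we have $\vv'-\bA\vv'=(\bI-\bLa)\vv'$, which makes a nonpositive contribution. Hence $\re\ip{\vf,\vv'-\bA\vv'}\ge c_2\|\vf\|^2$.

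For arbitrary $\vv$, put $\vf=\vv_B$ and $\vr=(\vv-\bD_z\bA\vv)_{B^c}$. Then $\vv-\vv'=\vr+(\bLa-\bA_{GG})^{-1}(\bA\vr)_G$. So $\|\vv\|\le C(\|\vf\|+\|\vr\|)$ and
\[
c_2\|\vf\|^2\le\re\ip{\vv_B,\vv-\bA\vv}+C\|\vf\|\|\vr\| .
\]
These two bounds give \eqref{eq:rob}.

Finally, choose $\beta$ after $k$, so small that the query budget is met and there are at most $e^{c_1n/4}$ sets $B$. Off $B$, the entries of $\bD_z$ are $n$-Lipschitz in $z$, and are $O(1/n)$ for $|z|\ge n^2$. A union bound over $B$ and a net of polynomial size in $z$ completes the proof.

\section{A First-Moment Bound for Equilibria}\label{app:kr}

Through $\vze=\vx+\vg(\vx)$ and $\vx=\vze_+$, equilibria correspond to the zeros of
\[
F(\vze)=\vze-\mathbf 1-\bA\vze_+ .
\]
Every zero has $\vze_+\ne\mathbf 0$. Almost surely, all $\bI-\bA_{SS}$ are invertible and no zero has a vanishing coordinate, since the relevant rational functions of $\bA$ are nonzero at $\bA=0$.

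Let $\tau=1/\sigma$. To $\vze$ we attach the support $S$ of $\vx=\vze_+$ and
\begin{gather*}
\varphi=|S|/n,\qquad r=\|\vx\|,\qquad\ve=\vx/r,\\
D=\tau(1-\mu\ip{\vx})/r,\quad M=D\ip{\ve},\quad\vy=\tau\vze/r-D .
\end{gather*}
Then $F(\vze)=0$ if and only if $\bW\ve=\vy$. At a zero, $\mathbf 1\le\vx-\bA\vx$, so $r\ge c$ and $|D|,|M|,\|\vy\|\le C$. By the Kac--Rice formula \cite[Ch.~6]{AW}, the expected number of zeros with a property $\mathcal P$ of $(\vze,\bW)$ is
\[
\int\E\big[|\det(\bI-\bA_{SS})|\,1_{\mathcal P}\mid\bW\ve=\vy\big]\,p_{\vze}\,d\vze ,
\]
where $p_{\vze}$ is the density of $F(\vze)$ at zero. We always include $\|\bW\|\le3$ in $\mathcal P$.

\emph{The density.} We have $\bW\ve\sim\mathcal N(0,\bI+\gamma\ve\ve^\T/n)$ and $\ip{\vy,\ve}=\tau-M$. For $\omega>0$, let
\begin{align}\label{eq:z}
\vz=\vy-(\tau-\omega)\ve=(\omega\vze_+-\tau\vze_-)/r-D ,
\end{align}
so that $\ip{\vz,\ve}=\omega-M$. Expanding the square gives
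\[
p_{\vze}=\frac{(\tau/r)^n}{\sqrt{(2\pi)^n(1+\gamma)}}\,e^{-\frac n2\left[\|\vz\|^2-(\omega-M)^2+\frac{(\tau-M)^2}{1+\gamma}\right]} .
\]
Define
\[
J(\omega,M)=\varphi\log\omega-\frac{(\omega-M)^2}2+\frac{(\tau-M)^2}{2(1+\gamma)} .
\]
Its maximum $J(M)$ over $\omega$ is attained at the solution $\omega_M$ of $\omega-\varphi/\omega=M$, and
\begin{align}\label{eq:Jp}
(1+\gamma)J'(M)=\omega_M+\gamma\varphi/\omega_M-\tau .
\end{align}
Note that $\omega_0=\sqrt\varphi$. The right side of \eqref{eq:Jp} increases on $M\ge0$, and on all of $\mathbb R$ if $\gamma\le0$. Put $\ell(\varphi)=\min_{M\ge0}J(M)$, which is continuous on $[0,1]$.

\emph{The determinant.} The singular value law of $\tau\bI-\bW_{SS}$ converges to that of $\tau-\sqrt\varphi\,\mathsf c$, where $\mathsf c$ is an elliptic element. The Brown measure of $\mathsf c$ is uniform on the ellipse with semi-axes $1\pm\gamma$ \cite{BL}; for $\gamma=1$ it is the semicircle law. The integral of $\log$ under the singular value law is the logarithmic potential at $\tau$ of this measure scaled by $\sqrt\varphi$. Outside the ellipse, the potential is $\log\omega+\gamma\varphi/(2\omega^2)$, where $\omega\ge\sqrt\varphi$ solves $\omega+\gamma\varphi/\omega=\tau$. Inside, it is $\frac12\log\varphi-\frac12+\tau^2/(2(1+\gamma)\varphi)$. By \eqref{eq:Jp}, it equals $\ell(\varphi)/\varphi$ in both cases.

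Given $\bW\ve=\vy$, the matrix $\bW$ is a rank-two perturbation of an unconditioned copy $\bW'$. Since $(\bI-\bA_{SS})\vx_S=\mathbf 1_S$, the least singular value of $\bI-\bA_{SS}$ is at most $1/r$. On $\|\bW\|\le3$, interlacing gives
\[
\tau^{|S|}|\det(\bI-\bA_{SS})|\le(C_\eps/r)\textstyle\prod_j(t_j^2+\eps^2)^{1/2},
\]
where the $t_j$ are the singular values of $\tau\bI-\bW'_{SS}$. The logarithm of the product is $\sqrt n/\eps$-Lipschitz in the Frobenius norm of $\bW'$. It is thus sub-Gaussian with variance $O(\eps^{-2})$. Letting $n\to\infty$ and then $\eps\to0$, the conditional $L^2$ norm of the left side on $\|\bW\|\le3$ is at most $r^{-1}e^{n\ell(\varphi)+o(n)}$. This is uniform in $\varphi$ by Dini's theorem.

\emph{The bound.} Divide the domain into cells on which $|S|$ is fixed and $\log r,D,M$ vary by at most $1/n$. On each cell, freeze $r$, $D$, and a bounded $\omega$ in \eqref{eq:z}. This changes $\vz$ by $O(1/n)$, and $d\vze=(r/\tau)^n(\tau/\omega)^{|S|}d\vz$. By Cauchy--Schwarz, the cell contributes at most
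\begin{align}\label{eq:cell}
\frac{e^{-n[J(\omega,M)-\ell(\varphi)]+o(n)}}{r}\,\E_{\vz}\Big[1_{\mathrm{cell}}\,\Prob(\mathcal P\mid\bW\ve=\vy)^{1/2}\Big],
\end{align}
where $\vz\sim\mathcal N(0,\bI)$. The sum of $1/r$ over the cells is polynomial in $n$. A uniformly positive exponential rate therefore excludes zeros w.e.p.

\emph{Localization.} Take $M\ge0$ and $\omega=\omega_M$, so that $J\ge\ell$. The empirical law of a Gaussian vector is close to $\mathcal N(0,1)$ w.e.p. By \eqref{eq:cell}, w.e.p.\ every zero with $M\ge0$ has $J(M)-\ell(\varphi)$ arbitrarily small and $\vz$ arbitrarily close to Gaussian in empirical law. Since $\omega\ve=(\vz+D)_+$, every limit point of the parameters satisfies
\begin{align}\label{eq:lim}
\varphi=w_0(D),\quad\omega_M^2=w_2(D),\quad J(M)=\ell(\varphi).
\end{align}
There are two possibilities. Either $J'(M)=0$, and then $D\ge0$ solves \eqref{eq:fp}. Or $M=0$ and $J'(0)>0$, which forces $D=0$, $\varphi=1/2$, and $\sigma>\sigma_c$.

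\section{Proof of Theorem~\ref{thm:eq}}

\emph{Existence and local uniqueness.} Let $\hat\vze=\hat\vx-\hat\vxi_-$. By Lemma~\ref{lem:se}, $\|F(\hat\vze)\|$ is as small as we wish, and the limiting law of $\hat\vze$ has no atom at zero. Let $\vze,\vze'$ lie in the ball of radius $\rho$ about $\hat\vze$. Let $B$ contain the indices where $|\hat\zeta_i|<1/n$ or where $\zeta_i,\zeta_i',\hat\zeta_i$ do not have the same sign. For a small constant $\rho$, we have $|B|\le\beta n$.

Put $\vv=\vze_+-\vze_+'$ and $\vf=F(\vze)-F(\vze')$, so that $\vze-\vze'=\bA\vv+\vf$. Off $B$, we have $\vv-\bD_0\bA\vv=\bD_0\vf$. Everywhere, $v_i(\vv-\bA\vv)_i\le v_if_i$. Then \eqref{eq:rob} gives $\|\vv\|\le C\|\vf\|$, and so
\[
\|\vze-\vze'\|\le C\|F(\vze)-F(\vze')\| .
\]
By invariance of domain, the image of the ball contains the open ball of radius $\rho/C$ about $F(\hat\vze)$. Hence $F$ has exactly one zero $\vze^\star$ in the ball, and $\|\vze^\star-\hat\vze\|\le C\|F(\hat\vze)\|$. The equilibrium $\vx^\star=\vze^\star_+$ has all the properties in (b).

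\emph{Global uniqueness.} We first exclude zeros with $M\le0$. Use \eqref{eq:cell} with $\omega=\sqrt\varphi$. In the cell, $\|\vz_+\|\ge\ip{\vz,\ve}=\sqrt\varphi-M$, whereas $\E\|\vz_+\|\le2^{-1/2}$. By Gaussian concentration, the rate is at least
\[
I(M)=J(\sqrt\varphi,M)-\ell(\varphi)+\tfrac12\big(\sqrt\varphi-M-2^{-1/2}\big)_+^2 .
\]
For $M\le0$, we have $I'(M)\le2^{-1/2}-\tau/(1+\gamma)<0$, so $I(M)\ge I(0)$. If $\varphi>1/2$, the last term of $I(0)$ is positive. If $\varphi\le1/2$, then $J'(0)<0$ and so $J(0)>\ell(\varphi)$. By continuity, $I(0)$ is bounded away from zero.

By the localization in Appendix~\ref{app:kr}, each remaining zero has $D\approx\Delta$ and a nearly Gaussian $\vz$, with errors as small as we wish. Since $\tau/r=D+\tau\mu\ip{\ve}$, it follows that
\[
\sigma r\approx b,\quad\vx\approx\kappa(a+b\vz)_+,\quad\vy\approx\vz+\gamma\ip{\vz,\ve}\ve .
\]
Fix such a $\vze$ and condition on $\bW\ve=\vy$. In Appendix~\ref{app:dec}, treat $\ve$ as the first query and set $\eta\ve=\vz$. The later steps use only the part of $\eta\ve$ orthogonal to $\ve$, where $\vz$ and $\vy$ agree. The last relation above controls the one changed entry of the error matrix. So Lemma~\ref{lem:dec}(a) holds under the conditional law. Part (b), with $\vu=\mathbf 0$, holds because $\vz$ is nearly Gaussian and the other columns are independent Gaussians.

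Now run LV-AMP. Appendix~\ref{app:se} applies, and $\vx\approx\kappa(a+\sigma\eta\vx)_+$. By \eqref{eq:contr}, $\|\vx^{t+1}-\vx\|^2\le\theta\|\vx^t-\vx\|^2$ up to small errors. For large $t$, the event $\mathcal P=\{\|\bA(\vx-\hat\vx)\|>\rho/2\}$ thus has exponentially small conditional probability. By \eqref{eq:cell}, w.e.p.\ no zero has this property. Since $\vze-\hat\vze=\bA(\vx-\hat\vx)-F(\hat\vze)$, all zeros lie in the ball. This proves (a).

\emph{Attraction.} Let $\vde=\vx-\vx^\star$ and $\vf=\bA\vde$, and let $V_i$ be the $i$th term of $V$. Then
\begin{align}\label{eq:Vi}
\dot V_i=\delta_i(f_i-\delta_i)+x_ig_i(\vx^\star),
\end{align}
and the last term is nonpositive. Fix a time $T$ up to which the solution exists. Set $H=\int_0^T\|\vde\|^2dt$ and $E_i=V_i(0)+\int_0^Tf_i^2dt$. From \eqref{eq:Vi}, we get $V_i(t)\le E_i$ and $\int_0^T\delta_i^2dt\le2E_i$.

Choose small constants $\alpha\gg\alpha'>0$. Let $B$ contain the indices with $|\hat\zeta_i|\notin[\alpha,1/\alpha]$, or $|\zeta_i^\star-\hat\zeta_i|>\alpha'$, or $E_i>\alpha'$. For small $\alpha$ and sufficiently small accuracy,
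\begin{align}\label{eq:B}
|B|/n\le2\beta/3+(V(0)+CH)/\alpha' .
\end{align}
Let $G=\hat S\setminus B$. We bound three kinds of species.
\begin{itemize}
\item For $i\in G$, we have $|x_i(t)-\hat x_i|^2\le C_\alpha\alpha'$ and $\delta_i(0)^2\le C_\alpha V_i(0)$. Hence $\dot\delta_i=\hat x_i(f_i-\delta_i)+r_i$ with $\int_0^Tr_i^2dt\le C_\alpha\alpha'E_i$.
\item For $i\notin G\cup B$, we have $g_i(\vx^\star)\le-\alpha/2$ and $\delta_i=V_i\le\alpha'$. Then \eqref{eq:Vi} gives $\int_0^T\delta_i^2dt\le2\alpha'E_i/\alpha$.
\item For $i\in B$, \eqref{eq:Vi} gives $\int_0^T\delta_i(\delta_i-f_i)dt\le V_i(0)$.
\end{itemize}

Suppose that $|B|\le\beta n$. For $t>T$, extend $\vde$ by zero off $G$, and by $\dot\vde=\mathrm{diag}(\hat\vx_G)(\bA_{GG}-\bI)\vde$ on $G$. This linear system is stable, since an eigenvector with $\re z\ge0$ would contradict \eqref{eq:rob}. Let $\vv(z)$ be the Laplace transform of the extension. For $i\in G$, the $i$th entry of $\vv-\bD_z\bA\vv$ is $(\delta_i(0)+\tilde r_i(z))/(z+\hat x_i)$, where $\tilde r_i$ is the transform of $r_i1_{[0,T]}$. Integrate \eqref{eq:rob} over the imaginary axis. Plancherel's theorem gives
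\[
H\le C_\alpha V(0)+C_\alpha\alpha'(V(0)+CH).
\]
For small $\alpha'$, this yields $H\le CV(0)$. If $V(0)$ is small, then \eqref{eq:B} and continuity in $T$ show that this bound holds for all $T$. Hence $V$ is bounded, and so are $\vx$ and $\dot\vx$. A square-integrable function with bounded derivative tends to zero, which proves~(c).

\section{Proof of Lemma~\ref{lem:diss}}

Let $\vde=\vx-\hat\vx$, $\vw=s\eta\vde$, $\lambda=\max(1,\kappa)$, and $\vxi=\kappa\hat\vxi/\lambda$. Then $\hat\vx=\lambda\vxi_+$ and $\vxi_-\le\hat\vxi_-$. By \eqref{eq:quad} and Lemma~\ref{lem:se}, up to an arbitrarily small error,
\[
\ip{\vde,\vg(\vx)}\le\ip{\vde,\vw}-\ip{\vx,\vxi_-}-\|\vde\|^2 .
\]
In each coordinate, maximizing over $x\ge0$ gives
\[
\delta w-x\xi_--\frac{\delta^2}{2\lambda}\le\frac\lambda2\big[(\xi+w)_+^2-\xi_+^2-2\xi_+w\big].
\]
By Lemmas~\ref{lem:dec} and~\ref{lem:se}, we may average the bracket over a Gaussian pair $(\xi,w)$. This pair has $\E\xi=a'>0$, $\Prob(\xi>0)=\phi$, $\E w=0$, and $\E w^2=s^2\|\vde\|^2$.

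The SE function $\Psi(v)=\E(a'+\sqrt vZ)_+^2$ has derivative $\Prob(Z>-a'/\sqrt v)$. It is concave because $a'>0$. Let $v$ be the variance of $\xi$, and $\chi=\E[\xi w]$. By Stein's identity, the bracket has mean
\[
\Psi(v+2\chi+\E w^2)-\Psi(v)-2\phi\chi\le\phi\,\E w^2 .
\]
The lemma follows, since $1-1/(2\lambda)-\lambda s^2\phi/2=c_0$.

\section{Proof of Lemma~\ref{lem:traj}}

Take a large constant $L>K$ and $h=e^{-L^2}$. Below, $C$ may depend on $T$ and $K$, but not on $L$. Let $f(u)=e^u$ for $e^u\le L$, and $f(u)=2L-L^2e^{-u}$ otherwise. Then $f\le\min(e^u,2L)$ and $0<f'\le\min(f,L)$. The algorithm is the Euler scheme
\[
\vu^0=\log\vx(0),\quad\bar\vx^j=f(\vu^j),\quad\vu^{j+1}=\vu^j+h\vg(\bar\vx^j),
\]
for $jh\le T$. Its SE is the scalar process
\begin{gather*}
X^j=f(U^j),\qquad U^{j+1}=U^j+h(H^j-X^j),\\
H^j=1-\mu\E X^j+N^j+\gamma\sigma^2\textstyle\sum_{i<j}R_{ji}X^i .
\end{gather*}
Here $U^0$ has the empirical law of $\vu^0$. The process $(N^j)$ is independent of $U^0$ and centered Gaussian, with $\E N^iN^j=\sigma^2\E X^iX^j$. The response is $R_{ji}=\E[\partial X^j/\partial N^i]$.

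As in Appendix~\ref{app:se}, Lemma~\ref{lem:dec} and Stein's identity show inductively that $\eta^*\bar\vx^j\approx\sigma\sum_iR_{ji}\bar\vx^i$. Hence w.e.p.\ the empirical law of $(\bar\vx^j,\mathbf 1+\bA\bar\vx^j)$ is within $h$ of the law of $(X^j,H^j)$ for all $j$. We now bound this process uniformly in~$L$.

\emph{Mass.} By Stein's identity, $\sum_iR_{ji}N^i$ is the orthogonal projection of $X^j$ onto the span of the $N^i$. This gives $\E(H^j)^2\le CL^2$ and
\begin{align*}
\E X^jH^j&\le\E X^j+(1+\gamma)\E X^jN^j\\
&\le\E X^j+(s/\sqrt2)\,\E(X^j)^2 ,
\end{align*}
where the last step uses $X^j\ge0$. For $p=1,2$, let $P_p(u)=\int_{-\infty}^uf^p$, so that $P_p\ge f^p/p$. Taylor's formula gives
\begin{multline}\label{eq:P}
\E P_p(U^{j+1})\le\E P_p(U^j)\\+h\,\E[(X^j)^p(H^j-X^j)]+CL^4h^2 .
\end{multline}
Take $p=1$. Since $s<\sqrt2$, Gronwall's inequality yields $\E X^j\le C$ and $h\sum_j\E(X^j)^2\le C$.

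\emph{Response.} Fix $i$, and let $v^j,p^j,y^j$ be the derivatives of $U^j,X^j,H^j$ with respect to $N^i$. Since $hf'\le1$,
\[
|v^{j+1}|+h|p^j|\le|v^j|+h|y^j| .
\]
Let $\omega_j=(1+\lambda h)^{i-j}$ and $Y_J=\sum_{j<J}\omega_j|y^j|$. Summing with these weights gives
\[
\omega_J|v^J|/h+\lambda\sum_{j\le J}\omega_j|v^j|+\sum_{j<J}\omega_j|p^j|\le Y_J .
\]
Suppose that $Y_J\le2$ surely, for every $i$. Then $\sum_{j\le J}\omega_j^2|v^j|^2\le4h/\lambda$. Since $|R_{ji}|\le\E[X^j|v^j|]$, Cauchy--Schwarz gives $\sum_{j\le J}\omega_j|R_{ji}|\le C/\sqrt\lambda$. Choose the constant $\lambda$ so that this is at most $1/(2\sigma^2)$. The relation $y^j=1\{j=i\}+\gamma\sigma^2\sum_{l<j}R_{jl}p^l$ then yields $Y_{J+1}\le1+Y_J/2\le2$. By induction the bound always holds, and so $|R_{ji}|\le Ch$.

\emph{Tails.} Summing the increments of $\max(U^j,-1)$ gives $h\sum_{i<j}X^i\le C+h\sum_{i<j}|H^i|$. By Gronwall's inequality,
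\[
|H^j|\le C\big(1+|N^j|+h\textstyle\sum_{i<j}|N^i|\big).
\]
Thus $\|H^j\|_{L^q}\le C\sqrt q\,(1+\|X^j\|_{L^2})$ for all $q\ge1$. By interpolation, $\|X^j\|_{L^2}\le C\|X^j\|_{L^3}^{3/4}$. H\"older's inequality now gives $\E[(X^j)^2(H^j-X^j)]\le C$. By \eqref{eq:P} with $p=2$, we get $\|X^j\|_{L^2}\le C$, which provides $R$. It also makes $H^j$ uniformly sub-Gaussian, so w.e.p.
\[
\|(\mathbf 1+\bA\bar\vx^j-L)_+\|\le\eps_L:=Ce^{-L^2/C}.
\]

\emph{Comparison.} Interpolate $\vu^j$ linearly to obtain $\bar\vu(t)$, and $\bar\vx^j$ as a step function to obtain $\bar\vx(t)$. Let $T'\le T$ be a time up to which the solution exists and $\ip{\vx}\le\sqrt L$. Put $\vu=\log\vx$, $\ve=\vx-f(\vu)\ge0$, and $\vd=f(\vu)-\bar\vx$.

The support of $\ve$ has size at most $n/\sqrt L$. For large $L$, a union bound shows that w.e.p.\ all principal submatrices of $\bA$ of this size have norm at most $1/2$. Since $x_i\ge L+e_i$ on the support,
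\[
\ip{\ve,\vg(\vx)}\le\|\ve\|(\eps_L+C\|\vd\|)-\|\ve\|^2/2 .
\]
The left side is the time derivative of $\ip{\Theta(\vu)}$, where $\Theta(u)=\int_{-\infty}^u(e^v-f(v))dv$. This quantity is nonnegative and vanishes at $t=0$. Let $\|\cdot\|_\Gamma^2=\int_0^{T'}e^{-2\Gamma t}\|\cdot\|^2dt$. Integration by parts gives $\|\ve\|_\Gamma\le C\eps_L+C\|\vd\|_\Gamma$.

Also $\vu-\bar\vu=\int_0^t(\bA-\bI)(\ve+\vd)$, and $f$ is $L$-Lipschitz. Therefore
\[
\|\vd\|_\Gamma\le(CL/\Gamma)(\|\ve\|_\Gamma+\|\vd\|_\Gamma)+CL^2h .
\]
Taking $\Gamma$ to be a large multiple of $L$, we obtain
\[
\textstyle\int_0^{T'}\|\vx-\bar\vx\|^2dt\le Ce^{CL-L^2/C},
\]
which tends to zero as $L\to\infty$. In particular, $\int_0^{T'}\|\vx\|^2dt\le C$. By (LV), this keeps $\vu$ bounded and gives $\ip{\vx}\le C<\sqrt L$. Hence we may take $T'=T$.

\section{Proof of Theorem~\ref{thm:dyn}}

(a) The hypothesis says that $c_0>0$. Condition on $\vx(0)$, fix $T$, and let $\vde=\vx-\vx^\star$. Run LV-AMP followed by the algorithm of Lemma~\ref{lem:traj}, and apply Lemma~\ref{lem:diss} to $\bar\vx(t)$. Both $\|\hat\vx-\vx^\star\|$ and $\int_0^T\|\vx-\bar\vx\|^2dt$ can be made arbitrarily small. Hence w.e.p.
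\[
V(\vx(T))+c_0\textstyle\int_0^T\|\vde\|^2dt\le V(\vx(0))+1\le C,
\]
where $C$ does not depend on $T$. Some $t\le T$ therefore satisfies $(1+t)\|\vde(t)\|^2\le C/\log(1+T)$.

On the support $S$ of $\vx^\star$, we have $\frac d{dt}\log\vx=(\bA-\bI)\vde$. So $\|(\log\vx(t))_S\|\le C\sqrt{1+t}$. If $x_i\ge x_i^\star$, then $V_i\le\delta_i$. Otherwise $i\in S$ and $V_i\le|\delta_i|(x_i^\star+|\log x_i|)$. It follows that
\[
V(\vx(t))\le C\sqrt{1+t}\,\|\vde(t)\|\le C/\sqrt{\log(1+T)} .
\]
For large $T$, Theorem~\ref{thm:eq}(c) applies from time $t$ on.

(b) The Sudakov--Fernique inequality bounds the mean of $\max\{\ip{\vx,\bW\vx}:\vx\ge0,\|\vx\|=1\}$ by $\sqrt2$; see also \cite{MRi}. Since $\sigma\sqrt2<1$, concentration gives $\frac d{dt}\ip{\vx}\le\ip{\vx}-c\|\vx\|^2$ w.e.p., so all solutions are bounded. The function $\ip{\vx}+\frac12\ip{\vx,(\bA-\bI)\vx}$ has time derivative $\frac1n\sum_ix_ig_i^2\ge0$. Almost surely, there are finitely many rest points. By LaSalle's principle, every positive solution converges. Its limit is an equilibrium, and so equals $\vx^\star$.

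\section{Proof of Theorem~\ref{thm:conv}}

(a) For $\mu=0$, we have $D=\tau/r>0$ and $M>0$. By Lemma~\ref{lem:fp}, \eqref{eq:fp} has no nonnegative solution. The localization in Appendix~\ref{app:kr} leaves only the limit point $D=0$. So w.e.p.\ every equilibrium has $r>K$.

(b) Use \eqref{eq:cell} with $\omega=\omega_M$ for all real $M$. If $s^2\varphi\le1$, then $J'(0)\le0$. Since $\gamma\le0$, \eqref{eq:Jp} gives $J(M)\ge\ell(\varphi)$ for all $M$, with equality only if $M\ge0$ and $J'(M)=0$. Then \eqref{eq:lim} would yield a nonnegative solution of \eqref{eq:fp}, which does not exist. So w.e.p.\ every equilibrium has $s^2\varphi>1$.

For $s^2\varphi\ge1$, the point $\tau$ lies in the support of the Brown measure of $\sqrt\varphi\,\mathsf c$, and hence in its spectrum. Zero is thus in the support of the limiting singular value law of $\tau\bI-\bW_{SS}$. Lipschitz statistics of the empirical singular value law have Gaussian deviation probabilities $e^{-cn^2}$. We may therefore take a union bound over all $S$ with $s^2\varphi\ge1$. W.e.p., each such $\bI-\sigma\bW_{SS}$ has at least $cn$ singular values below $1/K$. The rank-one term in $\bA$ removes at most one of them, so $\|(\bI-\bA_{SS})^{-1}\|>K$.

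\end{document}
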